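# Packing measure, Assouad dimension and local time of the Weierstrass function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be the graph of $W(x)=\sum_{n\ge0}\lambda^n\cos(2\pi b^nx)$, where $b\ge2$ is an integer and $1/b<\lambda<1$. Let $D=2+\log_b\lambda$. For all these parameters we prove that $G$ has non-$\sigma$-finite $D$-dimensional packing measure, that its Assouad dimension equals $D$, and that $W$ has a local time in every $L^p$, $p<\infty$. The second result answers a question of Fraser for integer $b$. For large $b$ we give an exact integral test for the packing measures of $G$. For $D>(1+\sqrt5)/2$ we prove that $0<\mathcal H^D(G)<\infty$.

## 1. Introduction

Fix an integer $b\ge 2$ and $\lambda\in(1/b,1)$. Put $\phi(x)=\cos 2\pi x$ and
$$W(x)=\sum_{i\ge0}\lambda^i\phi(b^ix),\qquad W_n(x)=\sum_{0\le i<n}\lambda^i\phi(b^ix),\qquad G=\{(x,W(x)):0\le x\le1\},$$
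$$\alpha=-\log_b\lambda,\qquad s=1-\alpha,\qquad D=1+s,\qquad \gamma=(b\lambda)^{-1}=b^{-s}.$$

### Previous results

The graph has box dimension $D$ (Kaplan, Mallet-Paret and Yorke [KMY]) and packing dimension $D$ (Rezakhanlou [Re]). Shen [Sh] proved that its Hausdorff dimension is $D$, following Ledrappier [Le] and Barański, Bárány and Romanowska [BBR]. Ren and Shen [RS] treated analytic $\phi$, and Iuzhakov and Liu recently treated non-integer $b$; see [Li]. These results do not decide whether the packing measure $\mathcal P^D(G)$ is finite, or whether the Hausdorff measure $\mathcal H^D(G)$ is positive.

The Assouad dimension $\dim_AE$ is the infimum of those $t$ for which every set $E\cap B(z,R)$ can be covered by $C_t(R/r)^t$ balls of radius $r<R$. Fraser [Fr, Question 17.11.1] asked for the value of $\dim_AG$. The best known upper bound is a quantitative bound strictly below $2$, due to Chrontsios-Garitsis [CG]. He also showed that all level sets have Assouad dimension below $1$. Bounds in terms of slices appear in [YSLL], and for Takagi functions in [ABK1]. For some Takagi functions the Assouad dimension of the graph exceeds its Hausdorff dimension [Yu].

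A *local time* of $W$ is a density of the image of Lebesgue measure on $[0,1]$ under $W$. Square integrable local times are known for randomised Weierstrass functions [Ro], and sharp level set estimates are known for prevalent Hölder functions [ABK2]. To my knowledge neither was known for $W$ itself.

### New results

Let $\psi:(0,1]\to(0,\infty)$ be non-decreasing with $\psi(2r)\le C\psi(r)$. Let $\mathcal P^\Psi$ be the packing measure with gauge $\Psi(r)=r^D\psi(r)$.

**Theorem A.**

1. *If $\int_0^1\psi(r)^{1/(D-1)}\,dr/r=\infty$, then $G$ is not $\sigma$-finite for $\mathcal P^\Psi$. In particular, $\mathcal P^D(G)=\infty$ for all $b$ and $\lambda$.*
2. *For each $\lambda$ there is $b_0(\lambda)$ with the following property. If $b\ge b_0(\lambda)$ and the integral converges, then $\mathcal P^\Psi(G)=0$.*

**Theorem B.** *For all $b$ and $\lambda$, $\dim_AG=D$. For every Lipschitz function $g$, every level set of $W+g$ in $[0,1]$ has Assouad dimension at most $D-1$.*

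**Theorem C.** *For all $b$ and $\lambda$:*

1. *$W$ has a local time. It lies in $L^p$ for all $1\le p<\infty$, and in the Sobolev space $H^\tau$ for all $\tau<s^2/(2\alpha)$.*
2. *For Lebesgue almost every $y\in W([0,1])$, the level set $W^{-1}\{y\}$ has Hausdorff dimension $D-1$.*
3. *If $D>(1+\sqrt5)/2$, then the local time is Hölder continuous and $0<\mathcal H^D(G)<\infty$.*

Part 3 covers, for example, $\lambda=1/2$ with $b\ge7$, and $b=2$ with $\lambda\ge0.77$. I do not settle A(2) or C(3) for the remaining parameters.

### Methods

The starting point is Orponen's proof [Or] that typical slices of certain self-similar sets have infinite packing measure. Almost every point lies infinitely often in a very small copy of an extremal piece of the set. Such a piece is isolated, so it supports packing balls that are large compared with its mass. A Vitali argument and Baire's theorem finish the proof. In Section 2 we apply this idea to the cusps of $W$ at $b$-adic rationals and obtain A(1). Integral tests of this kind for graphs of stable processes are due to Rezakhanlou and Taylor [RT].

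Showing that these packings are optimal requires control of local times. Sections 3 and 4 develop slice and local time estimates, which give Theorems B and C. Section 5 then proves A(2).

The main new tool is an inequality for Ledrappier's fibre entropies, valid for *every* invariant measure. It is converted into uniform counting bounds by averaging along orbits, in the manner of Furstenberg [Fu]. A related resampling of the past, for Haar measure, is used in [Li]. Lemma 5 follows the almost orthogonality method of Tsujii [Ts]. The link between bounded projected densities and positive Hausdorff measure appears in [PU, Ke, Ba].

### Notation

Constants $c,C>0$ may depend on $b,\lambda$ and other fixed data unless stated otherwise. A *level-$n$ interval* is an interval $I=[kb^{-n},(k+1)b^{-n}]\subset[0,1]$ with $k$ an integer. For such $I$ put
$$f_I(z)=\lambda^{-n}f((k+z)b^{-n}),\qquad z\in[0,1].$$
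Let $A_0=\gamma\|\phi'\|_\infty/(1-\gamma)$, so that $\|\gamma^nW_n'\|_\infty\le A_0$. For $A\ge A_0$, let $\mathcal F_A$ be the class of functions $W+g$ on $[0,1]$ with $\operatorname{Lip}g\le A$. These functions are uniformly $\alpha$-Hölder. The identity $W(x)=W_n(x)+\lambda^nW(b^nx)$ shows that
$$f\in\mathcal F_A\ \Longrightarrow\ f_I\in\mathcal F_A. \tag{1}$$
We write $\rho_f$ for the image under $f$ of Lebesgue measure on $[0,1]$, and $\mu$ for its image under $x\mapsto(x,W(x))$.

## 2. Packing at the cusps: proof of Theorem A(1)

The premeasure $P^\Psi(E)$ is the limit, as $\delta\to0$, of the supremum of $\sum\Psi(r_i)$ over families of disjoint closed balls centred in $E$ with radii $r_i\le\delta$. Then $\mathcal P^\Psi(E)$ is the infimum of $\sum P^\Psi(E_i)$ over countable covers of $E$. Put $\psi_n=\psi(b^{-n})$. The integral in Theorem A diverges exactly when $\sum\psi_n^{1/s}=\infty$.

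**Reduction.** If $G$ is $\sigma$-finite, it is a countable union of sets of finite premeasure. Their closures also have finite premeasure, because $\Psi$ is doubling. By Baire's theorem, one closure contains the graph $G_U$ over an open interval $U\subset(0,1)$. So it suffices to prove that $P^\Psi(G_U)=\infty$ for every such $U$.

**Cusps.** For $0<|u|\le1/2$,
$$W(0)-W(u)=\sum_i\lambda^i(1-\cos2\pi b^iu)\ge c|u|^\alpha,$$
as one sees from a term with $1/(2b)<b^i|u|\le1/2$. Also
$$|W_n(x+u)-W_n(x)|\le A_0\gamma^{-n}|u|=A_0(b^n|u|)^s|u|^\alpha .$$
Hence there is $a\in(0,1/6)$ such that, for all $n$,
$$c|u|^\alpha\le W(x_0)-W(x_0+u)\le C|u|^\alpha\qquad(x_0\in b^{-n}\mathbb Z,\ |u|\le3ab^{-n}). \tag{2}$$

**Recurrence.** Choose positive $\varepsilon_n\to0$ with $\sum\varepsilon_n\psi_n^{1/s}=\infty$. Round $\varepsilon_n\psi_n^{1/s}$ down to an integer power $\delta_n=b^{-l_n}$, and let $\mathcal N=\{n:n^{-2}\le\delta_n<1\}$. Then
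$$\delta_n\to0,\qquad \sum_{n\in\mathcal N}\delta_n=\infty,\qquad \psi_n\delta_n^{-s}\to\infty.$$
For $n\in\mathcal N$, let $E_n\subset[0,1]$ be the set where the base-$b$ digits in positions $n+1,\dots,n+l_n$ vanish. Then $|E_n|=\delta_n$, and for $n<m$,
$$|E_n\cap E_m|\le\delta_n\delta_m+b^{n-m}\delta_m .$$
So each partial sum of $\sum_{n\in\mathcal N}1_{E_n}$ has variance at most three times its mean. By Chebyshev's inequality, almost every $x$ lies in infinitely many $E_n$.

**Balls in one cusp.** Let $n\in\mathcal N$ be large and $x_0\in b^{-n}\mathbb Z$. Put $\ell=\delta_nb^{-n}$ and $r=ab^{-n}$, so that $\ell\le r\le\ell^\alpha$. By (2) and continuity, the graph over $[x_0,x_0+\ell]$ contains at least $c\ell^\alpha/r$ points whose heights are $3r$-separated. The balls of radius $r$ about these points are disjoint. Their total weight is at least
$$c\,\ell^\alpha r^{-1}\Psi(r)\ge c'\,\ell\,\psi_n\delta_n^{-s}. \tag{3}$$

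Suppose that $(x,W(x))$ is within $2r$ of one of the centres. Then $|x-x_0|\le3r$ and $W(x_0)-W(x)\le C\ell^\alpha$. By (2),
$$x\in\Delta(n,x_0):=[x_0-C_1\ell,\ x_0+C_1\ell]$$
for a constant $C_1\ge2$. This is the isolation property.

It implies that balls from two cusps are disjoint whenever the two intervals $\Delta$ are disjoint. Indeed, if two balls meet, the centre of the smaller lies in the double of the larger. Its first coordinate then lies in both intervals.

**Conclusion.** For any $n_0$, the intervals $\Delta(n,x_0)\subset U$ with $n\in\mathcal N$ and $n\ge n_0$ cover almost all of $U$. Vitali's covering lemma gives a disjoint subfamily of total length at least $c|U|$. By (3), the associated balls form a packing of $G_U$ with radii at most $b^{-n_0}$ and weight at least
$$c|U|\inf_{n\ge n_0}\psi_n\delta_n^{-s}.$$
This tends to infinity with $n_0$. ∎

## 3. Uniform slice estimates and Theorem B

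### 3.1 Coding

Let $\Omega=\{0,\dots,b-1\}^{\mathbb Z}$, with left shift $\sigma$. A point $\omega$ has a *future* $X=(\omega_1,\omega_2,\dots)$ and a *past* $J=(\omega_0,\omega_{-1},\dots)$. Write $X_n$ and $J_n$ for their first $n$ entries, and $J^{(n)}$ for the past of $\sigma^{-n}\omega$. Define
$$x=\sum_{i\ge1}\omega_ib^{-i},\qquad \theta_n(z)=b^{-n}\Big(z+\sum_{0\le i<n}\omega_{-i}b^i\Big),$$
$$S_J(z)=\sum_{n\ge1}\gamma^n\phi'(\theta_nz),\qquad Y_J(z)=W(z)+\int_0^zS_J .$$
The map $\theta_n$ depends only on $J_n$, and $x\circ\sigma^{-n}=\theta_nx$. We have $Y_J\in\mathcal F_{A_0}$. Each $S_J$ is real analytic, and each of its derivatives is bounded uniformly in $J$.

Splitting the series gives the first identity below, and integrating it gives the second:
$$S_J(z)=\gamma^nW_n'(\theta_nz)+\gamma^nS_{J^{(n)}}(\theta_nz), \tag{4}$$
$$Y_{J^{(n)}}(\theta_nz)=\lambda^nY_J(z)+c_n(J). \tag{5}$$
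Here $c_n(J)$ does not depend on $z$. We also have
$$J\ne J'\ \Longrightarrow\ S_J\not\equiv S_{J'}. \tag{6}$$
Indeed, $S_J$ is an absolutely convergent trigonometric series on $\mathbb R$. Its coefficient of $e^{2\pi iz/b^n}$ determines $e^{2\pi i\theta_n(0)}$, and hence $J_n$.

The functions $Y=Y_J(x)$ and $S=S_J(x)$ are continuous on $\Omega$. For a $\sigma$-invariant probability measure $\nu$, define Shannon entropies in base $b$ by
$$h=H(\omega_1\mid J),\qquad p=H(\omega_1\mid J,Y),\qquad q=H(\omega_0\mid X,S).$$
Thus $h\le1$ is the entropy of $\nu$. We have the standard relations
$$H(X_n\mid J)=H(J_n\mid X)=nh,\qquad nh\le H(X_n)=H(J_n)=nh+o(n).$$

We use two more standard facts.

*Finite approximation.* By martingale convergence, for each $\varepsilon>0$ there is a finite-valued variable $Q$ with $H(\omega_0\mid Q)\le q+\varepsilon$, of the following form. It records $X_r$ for some $r$, and the cell containing $S$ in a finite partition of $\mathbb R$ into intervals. The endpoints can be chosen not to be atoms of the law of $S$. The same holds for $p$, with $\omega_1,J_r,Y$ in place of $\omega_0,X_r,S$.

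*Fano's inequality.* Suppose that $Q$ takes $N$ values and can be guessed from $Z$ with error probability $\eta$. Then $H(Q\mid Z)\le H(\eta,1-\eta)+\eta\log_b N$. This bound is concave in $\eta$ and tends to $0$ with $\eta$.

### 3.2 The entropy inequality

**Proposition 1.** *If $\nu$ is ergodic, then $q\le\alpha h$ and $p\le sh$. For every invariant $\nu$, we have $q\le\alpha$ and $p\le s$.*

*Proof.* By Birkhoff's theorem, the ergodic component of $\omega$ is almost surely a function of $J$, and also a function of $X$. So $p$ and $q$ are the averages of their values on the ergodic components. We may therefore assume that $\nu$ is ergodic.

By (5), $(J,Y,X_n)$ generates the same $\sigma$-algebra as $(J,Y)\circ\sigma^n$. By (4), $(X,S,J_n)$ generates the same $\sigma$-algebra as $(X,S)\circ\sigma^{-n}$. The chain rule gives
$$H(X_n\mid J,Y)=np,\qquad H(J_n\mid X,S)=nq. \tag{7}$$
For the same reason, the corresponding conditional information functions are Birkhoff sums. If $p>0$, the conditional probability of the observed word $X_n$ given $(J,Y)$ therefore tends to $0$ almost surely. So the conditional law of $X$ given $(J,Y)$ is almost surely non-atomic. Likewise, if $q>0$, the conditional law of $J$ given $(X,S)$ is almost surely non-atomic.

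**Step 1: $q\le\alpha h$.** Assume $q>0$. Let $J'$ be a conditionally independent copy of $J$ given $(X,S)$. Almost surely $J'\neq J$ and $S_{J'}(x)=S_J(x)$. By (6), $x$ is a zero of finite order of the analytic function $u=S_J-S_{J'}$.

Put $m=\lfloor sn\rfloor$, so that $b^{-m}$ is comparable to $\gamma^n$. We claim that
$$H(X_m\mid J_n,J_n')=o(n). \tag{8}$$
Let $\mathcal E_K$ be the event that $u^{(k)}(x)=0$ and $|u^{(k+1)}(x)|\ge1/K$ for some $0\le k<K$. Then $\mathbb P(\mathcal E_K)\to1$ as $K\to\infty$.

Truncate both series in $u$ after $n$ terms. This gives a function $u_n$, determined by $(J_n,J_n')$, with
$$\|u_n\|_{C^{K+1}}\le C_K,\qquad \|u-u_n\|_{C^{K+1}}\le C_K\gamma^n.$$
Divide $[0,1]$ into $O_K(1)$ equal intervals on which each $u_n^{(k+1)}$, $k<K$, varies by at most $1/(4K)$. Suppose that $\mathcal E_K$ holds and $n$ is large in terms of $K$. Then for some $k<K$ we have $|u_n^{(k)}(x)|\le C_K\gamma^n$, while $|u_n^{(k+1)}|\ge1/(2K)$ throughout the interval containing $x$.

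Given $(J_n,J'_n)$, this confines $x$ to $O_K(1)$ intervals of length $O_K(\gamma^n)$. So it confines $X_m$ to $O_K(1)$ values. Hence
$$H(X_m\mid J_n,J_n')\le O_K(1)+m\,\mathbb P(\mathcal E_K^c).$$
Letting $n\to\infty$ and then $K\to\infty$ proves (8).

By conditional independence and (7), $H(J_n'\mid X,J)=nq$. The chain rule and (8) now give
$$mh+nh+nq\le H(X_m,J_n,J_n')\le 2nh+o(n).$$
Therefore $sh+q\le h$, as required.

**Step 2: $p\le sh$.** Assume $p>0$. Let $X'$ be a conditionally independent copy of $X$ given $(J,Y)$, and let $x'$ be the number it codes. Almost surely $x'\ne x$ and $Y_J(x')=Y_J(x)$.

Now put $m=\lceil sn/\alpha+\sqrt n\rceil$. We claim that
$$H(J_n\mid X_m,X_m')\le nq+o(n). \tag{9}$$
Let $\tilde x,\tilde x'$ be the numbers coded by $X_m,X'_m$ followed by zeros. For $k\le n$ define
$$\widehat S_k=-\frac{W(\theta_k\tilde x)-W(\theta_k\tilde x')}{\theta_k\tilde x-\theta_k\tilde x'},$$
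with value $0$ if $\tilde x=\tilde x'$. This is a function of $(J_k,X_m,X_m')$. By (5) and Hölder continuity,
$$|Y_{J^{(k)}}(\theta_k\tilde x)-Y_{J^{(k)}}(\theta_k\tilde x')|=\lambda^k|Y_J(\tilde x)-Y_J(\tilde x')|\le C\lambda^{k+m}.$$
Divide by $b^{-k}|\tilde x-\tilde x'|$ and apply the mean value theorem to $Y_{J^{(k)}}-W$. Since $\gamma^{-k}\lambda^m\le\lambda^{\sqrt n}$, we obtain
$$|\widehat S_k-S\circ\sigma^{-k}|\le Cb^{-k}+\frac{C\lambda^{\sqrt n}}{|\tilde x-\tilde x'|}.$$
Because $x\ne x'$ almost surely, this tends to $0$ in probability, uniformly for $\sqrt n\le k\le n$.

Fix a finite approximation $Q$ with $H(\omega_0\mid Q)\le q+\varepsilon$. The variable $S\circ\sigma^{-k}$ has the law of $S$, which gives no mass to the partition endpoints. Also, $J_k$ determines $X_r\circ\sigma^{-k}$ when $k\ge r$. So $Q\circ\sigma^{-k}$ can be guessed from $(J_k,X_m,X_m')$ with error probability $o(1)$, uniformly for $\sqrt n\le k\le n$. By Fano's inequality and invariance,
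$$H(\omega_{-k}\mid J_k,X_m,X_m')\le q+\varepsilon+o(1)$$
for these $k$. The terms with $k<\sqrt n$ are each at most $1$. Summing over $k<n$ proves (9), since $\varepsilon$ is arbitrary.

By (7), $H(X_m'\mid J,X)=mp$. Hence
$$nh+mh+mp\le H(J_n,X_m,X_m')\le2mh+nq+o(n).$$
So $h-q\le(s/\alpha)(h-p)$. Step 1 gives $h-q\ge sh$. Thus $h-p\ge\alpha h$, which is the claim. ∎

### 3.3 Counting

Define
$$N_n(f)=\sup_y\#\{I\text{ of level }n:\operatorname{dist}(y,f(I))\le\lambda^n\},$$
$$M_n=\sup_{z\in[0,1],\,t\in\mathbb R}\#\{0\le k<b^n:|W_n'((z+k)/b^n)-t|\le1\}.$$

**Proposition 2.** *For every $\varepsilon>0$ and $A\ge A_0$ there is $C$ such that, for all $n$,*
$$\sup_{f\in\mathcal F_A}N_n(f)\le Cb^{(s+\varepsilon)n},\qquad M_n\le Cb^{(\alpha+\varepsilon)n}.$$

*Proof.* **The functions $Y_J$.** Let $N_n=\max_JN_n(Y_J)$, and choose $J,y$ attaining the maximum. Form a random $\omega$ with this fixed past, with $X_n$ uniform on the words of the $N_n$ counted intervals, and with all later digits zero. Then $|Y-y|\le C\lambda^n$.

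Let $\nu_n$ be the average of the laws of $\sigma^k\omega$ over $0\le k<n$. Pass to a subsequence along which $n^{-1}\log_bN_n$ tends to its upper limit and $\nu_n$ converges weakly. The limit $\nu$ is invariant. By Proposition 1 there is a finite approximation $Q$, built from $J_r$ and $Y$, with $H_\nu(\omega_1\mid Q)\le s+\varepsilon$. Its cells have $\nu$-null boundaries, so $H_{\nu_n}(\omega_1\mid Q)\to H_\nu(\omega_1\mid Q)$.

The word $X_k$ determines $J\circ\sigma^k$. By (5), it also determines $Y\circ\sigma^k$ up to an error $C\lambda^{n-k}$. So $Q\circ\sigma^k$ is guessed correctly from $X_k$ unless $Y\circ\sigma^k$ is within $C\lambda^{n-k}$ of the finite set $Z$ of partition endpoints. For every $\delta>0$, the error probability averaged over $k<n$ is at most
$$\nu_n\{\operatorname{dist}(Y,Z)\le\delta\}+O_\delta(1/n).$$
Since $\nu\{Y\in Z\}=0$, weak convergence shows that this average error tends to $0$. By Fano's inequality, $\sum_{k<n}H(Q\circ\sigma^k\mid X_k)=o(n)$. Conditional entropy is concave in the joint law, so
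$$\log_bN_n=\sum_{k<n}H(\omega_{k+1}\mid X_k)\le\sum_{k<n}H(\omega_{k+1}\mid Q\circ\sigma^k)+o(n)\le nH_{\nu_n}(\omega_1\mid Q)+o(n).$$
Thus $\limsup n^{-1}\log_bN_n\le s$.

**The bound for $M_n$.** Choose $z,t$ attaining $M_n$. Fix a future coding $z$. Let $J_n$ be uniform on the $M_n$ words with $|W_n'(\theta_nz)-t|\le1$, and set all earlier digits to zero. By (4), $|S-\gamma^nt|\le C\gamma^n$. By (4) again, $J_k$ determines $S\circ\sigma^{-k}$ up to an error $C\gamma^{n-k}$. It also determines $X\circ\sigma^{-k}$. The preceding argument, with $\sigma^{-1},\omega_0,X,S,q$ in place of $\sigma,\omega_1,J,Y,p$, gives $\limsup n^{-1}\log_bM_n\le\alpha$.

**Lipschitz perturbations.** Let $N_n^*=\sup_{f\in\mathcal F_A}N_n(f)$, and let $k=\lceil\alpha n\rceil$. Every $f\in\mathcal F_A$ differs from $Y_{(0,0,\dots)}$ by a $2A$-Lipschitz function. So for each level-$k$ interval $I$, (5) gives a past $J$ with
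$$f_I=Y_J+\text{constant}+O(\gamma^k).$$
We have $\gamma^k\le\lambda^{n-k}$. Counting first the level-$k$ ancestors, and then their descendants, gives $N_n^*\le CN_k^*N_{n-k}$. After $O(\log n)$ iterations the first index is bounded. The accumulated constants are polynomial in $n$, so $\limsup n^{-1}\log_bN_n^*\le s$. ∎

### 3.4 Proof of Theorem B

Let $I$ have level $n$, and let $R$ be a square of side $b^{-n}$ lying over $I$. Consider the level-$(n+m)$ intervals in $I$ over which $G$ meets $R$. They correspond to level-$m$ intervals whose images under $W_I$ meet a fixed interval of length $\gamma^n$. By (1) and Proposition 2, their number is at most
$$Cb^{(s+\varepsilon)m}\max(1,\gamma^n/\lambda^m).$$
Over each of them, $G\cap R$ has height at most $C\min(b^{-n},\lambda^{n+m})$. That part of $G\cap R$ is therefore covered by
$$Cb^m\min(1,\lambda^m/\gamma^n)$$
squares of side $b^{-n-m}$. The product of the two bounds is $Cb^{(D+\varepsilon)m}$. Hence $\dim_AG\le D$. The reverse inequality holds because $G$ has box dimension $D$.

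Finally, let $f\in\mathcal F_A$. By (1) and Proposition 2, a level set of $f$ meets at most $Cb^{(s+\varepsilon)m}$ level-$(n+m)$ intervals inside any level-$n$ interval. So its Assouad dimension is at most $s$. ∎

## 4. Local times and Theorem C

For a $1$-periodic Lipschitz function $v$ and $F>0$, write
$$\|v\|_{(F)}=\|v\|_2+F^{-1}\|v'\|_2,$$
with norms taken over one period. We prove the following two estimates.

**Proposition 3.** *If $0<\beta<s/(2\alpha)$, then for all such $v$ and all $\xi\ne0$,*
$$\Big|\int_0^1e^{i\xi W}v\Big|\le C_\beta|\xi|^{-\beta}\|v\|_{(|\xi|)}.$$

**Proposition 4.** *Let $\chi\ge0$ and $g$ be Lipschitz on $\mathbb R$, with $\chi$ compactly supported. The image $\rho$ of $\chi\,dx$ under $W+g$ belongs to $H^\tau$ for every $\tau<s^2/(2\alpha)$. Its norm is bounded in terms of $\chi$, $\tau$ and an upper bound for $\operatorname{Lip}g$.*

**Lemma 5.** *Let $\Phi$ be real, smooth and $1$-periodic, with $\|\Phi''\|_\infty\le F^2$. For an integer $B\ge2$, put $z_k=(z+k)/B$ and*
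$$Tv(z)=\frac1B\sum_{k=0}^{B-1}e^{i\Phi(z_k)}v(z_k),\qquad \kappa=\sup_{z,t}\frac1B\sum_{k=0}^{B-1}\frac1{1+|\Phi'(z_k)-t|/F}.$$
*Then $\|Tv\|_2\le C\sqrt\kappa\,\|v\|_{(F)}$, where $C$ is absolute. Moreover, $Tv$ is $1$-periodic, $\|Tv\|_2\le\|v\|_2$, and $(Tv)'=B^{-1}T(i\Phi'v+v')$.*

*Proof.* The last three assertions are immediate. For the first, put
$$\partial=\frac BF\frac d{dz},\qquad e_{kl}=e^{i(\Phi(z_k)-\Phi(z_l))},\qquad u_{kl}=\frac{\Phi'(z_k)-\Phi'(z_l)}F .$$
Then $(1+\partial)e_{kl}=(1+iu_{kl})e_{kl}$ and $|\partial u_{kl}|\le2$. Integration by parts gives
$$\|Tv\|_2^2=B^{-2}\sum_{k,l}\int_0^1e_{kl}\,(1-\partial)\Big[\frac{v(z_k)\overline{v(z_l)}}{1+iu_{kl}}\Big]dz.$$
The boundary terms cancel in the sum, since $z\mapsto z+1$ permutes the pairs $(k,l)$ modulo $B$. With $V=|v|+|v'|/F$, the right side is at most
$$CB^{-2}\int_0^1\sum_{k,l}\frac{V(z_k)V(z_l)}{1+|u_{kl}|}\,dz\le C\kappa B^{-1}\int_0^1\sum_kV(z_k)^2dz=C\kappa\|V\|_2^2 .$$
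Here we used $2V(z_k)V(z_l)\le V(z_k)^2+V(z_l)^2$. ∎

*Proof of Proposition 3.* By conjugation we may assume $\xi>0$. Take $B=b^n$, $\Phi=\xi W_n$ and $F=\xi$, where $\xi\ge\xi_0:=1+\|W_n''\|_\infty$. A change of variables gives
$$\int_0^1e^{i\xi W}v=\int_0^1e^{i\lambda^n\xi W}\,Tv. \tag{10}$$

The range of $W_n'$ is covered by $Cb^n$ consecutive unit intervals. Each contains $W_n'(z_k)$ for at most $M_n$ indices $k$. Summing a harmonic series gives $\kappa\le CnM_nb^{-n}$. Next,
$$\frac{(Tv)'}{\lambda^n\xi}=T(i\gamma^nW_n'v)+\gamma^nT(v'/\xi),\qquad \|\gamma^nW_n'v\|_{(\xi)}\le(A_0+1)\|v\|_{(\xi)}.$$
Lemma 5 therefore gives
$$\|Tv\|_{(\lambda^n\xi)}\le C\big((nM_nb^{-n})^{1/2}+\gamma^n\big)\|v\|_{(\xi)},$$
with $C$ independent of $n$.

Since $\alpha\beta<s/2$, Proposition 2 lets us fix $n$ so that the factor on the right is at most $\lambda^{\beta n}$. Iterate (10) until the frequency falls below $\xi_0$. Then bound the integral by the $L^2$ norm of the test function. The result is at most $(\xi_0/\xi)^\beta\|v\|_{(\xi)}$. For $\xi<\xi_0$ this bound is trivial. ∎

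*Proof of Proposition 4.* Fix $\beta$ as in Proposition 3, and let $R=b^n$. Put $\chi_k(x)=\chi(x)\max(0,1-|Rx-k|)$. Let $\rho_k$ be the image of $\chi_k\,dx$ under $W+g$, so that $\rho=\sum_k\rho_k$.

If $\sum|c_k|^2=1$, then the periodisation $v$ of $\sum c_k\chi_ke^{i\xi g}$ satisfies $\|v\|_{(|\xi|)}\le CR^{-1/2}(1+R/|\xi|)$. Proposition 3 and duality give
$$\sum_k|\widehat{\rho_k}(\xi)|^2\le CR^{-1}|\xi|^{-2\beta}(1+R/|\xi|)^2. \tag{11}$$

Choose a smooth $\zeta$ supported in $[-1,1]$ such that $\widehat\zeta$ vanishes at $0$ to order greater than $\beta+1$ and has no zeros in $1\le|\xi|\le b$. A high derivative of a narrow bump function will do. Put $\zeta_R(y)=R\zeta(Ry)$.

Since $R^{-1}\le\lambda^n$, Proposition 2 shows that each point lies in the supports of at most $CR^{s+\varepsilon}$ of the functions $\zeta_R*\rho_k$. Here we apply it on each integer translate of $[0,1]$ that meets the support of $\chi$. By Cauchy–Schwarz, Plancherel and (11),
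$$\int_{R\le|\xi|\le bR}|\widehat\rho|^2\le C\|\zeta_R*\rho\|_2^2\le CR^{s+\varepsilon}\int|\widehat\zeta(\xi/R)|^2\sum_k|\widehat{\rho_k}(\xi)|^2d\xi\le CR^{s+\varepsilon-2\beta}.$$
The number $2\beta-s-\varepsilon$ can be taken arbitrarily close to $s/\alpha-s=s^2/\alpha$. Summing over $n$ finishes the proof. ∎

*Proof of Theorem C.* Apply Proposition 4 with a fixed $\chi\ge1_{[0,1]}$. It shows that each $\rho_f$, $f\in\mathcal F_{A_0}$, has a density $L_f$, and that these densities are uniformly bounded in $L^2$. If $s^2>\alpha$, they are uniformly bounded in $L^\infty$, by Sobolev embedding.

(1) For $\chi(x)=\max(0,1-|x|)$ and $g=0$, periodicity gives $\rho=\rho_W$. Hence $L_W\in H^\tau$.

Proposition 2 gives $\rho_W([y-r,y+r])\le C_\varepsilon r^{1-\varepsilon}$ for all small $\varepsilon>0$. So the Littlewood–Paley piece of $L_W$ at frequency $2^k$ has $L^\infty$ norm $O(2^{\varepsilon k})$. Its $L^2$ norm is $O(2^{-\tau k})$ for a fixed $\tau>0$. For $2\le p<\infty$ and small enough $\varepsilon$, interpolation shows that the $L^p$ norms of the pieces are summable. Smaller $p$ follow because $L_W$ has compact support.

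(2) For $I$ of level $n$, the image under $W$ of Lebesgue measure on $I$ has density $L^I(y)=\gamma^nL_{W_I}(\lambda^{-n}y)$. Thus
$$\int L^I=b^{-n},\qquad \int(L^I)^2\le Cb^{-n}\gamma^n. \tag{12}$$
By Cauchy–Schwarz, $|\{L^I>0\}|\ge c\lambda^n$. If $y=W(x)$ with $x\in I$, then $L^I$ is supported within $C\lambda^n$ of $y$. Hence no point of $W([0,1])$ is a density point of $\{L_W=0\}$. So $L_W>0$ almost everywhere on $W([0,1])$.

Disintegrate Lebesgue measure into probability measures $m_y$ on the level sets. Then $m_y(I)=L^I(y)/L_W(y)$ for almost every $y\in W([0,1])$. By (12), for almost every such $y$ and every $0<t<s$,
$$\sum_nb^{tn}\sum_{I\text{ of level }n}m_y(I)^2<\infty.$$
So $m_y$ has finite $t$-energy, and the level set has Hausdorff dimension at least $s$. Theorem B gives the upper bound.

(3) The hypothesis is equivalent to $s^2>\alpha$. Then $L_W\in H^\tau$ for some $\tau>1/2$, so $L_W$ is Hölder continuous. A square of side $b^{-n}$ over a level-$n$ interval $I$ has $\mu$-measure at most
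$$b^{-n}\gamma^n\|L_{W_I}\|_\infty\le Cb^{-nD}.$$
The mass distribution principle gives $\mathcal H^D(G)>0$. By Hölder continuity, $G$ is covered by $Cb^{nD}$ such squares, so $\mathcal H^D(G)<\infty$. ∎

**Remark.** Sections 3 and 4 used only that $\phi$ is real analytic and $1$-periodic, that (6) holds, and that $G$ has box dimension $D$. For real analytic periodic $\phi$, Ren and Shen [RS] prove both (6), their condition (H), and $\dim_HG=D$, unless $W$ is real analytic. So Theorems B and C hold for every such $\phi$ for which $W$ is not real analytic.

## 5. Sharpness of the packing: proof of Theorem A(2)

Fix $\lambda$, with $\phi(x)=\cos 2\pi x$. Both $\gamma$ and $A_0$ tend to $0$ as $b\to\infty$. We take $b$ large enough that $A_0\le1/2$.

**Lemma 6.** *There are $b_0(\lambda)$ and $c>0$ such that, for $b\ge b_0$ and every $f=W+g\in\mathcal F_{A_0}$, we have $L_f\ge c$ almost everywhere on $[g(0)-\frac12,\,g(0)+\frac12]$.*

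*Proof.* We may assume $g(0)=0$. Apply Lemma 5 with $B=b$, $\Phi=\xi\phi$ and $F=\varepsilon\xi$, where $0<\varepsilon<1$ and $\xi\ge4\pi^2\varepsilon^{-2}$.

Each set $\{|\phi'-t|\le\varepsilon^{2/3}\}$ consists of at most two arcs of the circle, of length $O(\varepsilon^{1/3})$. Hence $\kappa\le C(\varepsilon^{1/3}+b^{-1})$, and
$$\|Tv\|_{(\varepsilon\lambda\xi)}\le C\big(\varepsilon^{1/6}+b^{-1/2}+\gamma/\varepsilon\big)\|v\|_{(\varepsilon\xi)},$$
with $C$ absolute. Choose $\varepsilon=\varepsilon(\lambda)$ small and then $b$ large, so that this factor is at most $\lambda^2$.

Fix a Lipschitz function $\chi:[0,1]\to[0,1]$ that vanishes at the endpoints and equals $1$ on $[1/16,15/16]$. Iterating (10) with $n=1$ and $v=\chi e^{i\xi g}$ gives
$$\Big|\int_0^1\chi e^{i\xi f}\Big|\le\frac{C_\lambda}{1+\xi^2}\qquad(\xi\in\mathbb R), \tag{13}$$
uniformly in $g$ and in large $b$.

Now let $b\to\infty$. Then $\|g\|_\infty\le A_0\to0$. For each $N$, the vector $(x,bx,\dots,b^Nx)$ modulo $1$ converges in law to independent uniform variables $U_0,\dots,U_N$. This follows from Weyl's criterion, since a non-zero integer polynomial does not vanish at large $b$. So for each $\xi$, the integral in (13) converges, uniformly in $g$, to
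$$\mathbb E\big[\chi(U_0)e^{i\xi(\cos2\pi U_0+Z)}\big],\qquad Z=\sum_{n\ge1}\lambda^n\cos2\pi U_n .$$
By (13), dominated convergence and Fourier inversion, the corresponding densities converge uniformly.

The law of $\cos2\pi U_0$, weighted by $\chi(U_0)$, has density at least $1/\pi$ on $[-0.9,0.9]$. So the limiting density is at least $\pi^{-1}\mathbb P(|Z|<0.4)>0$ on $[-\frac12,\frac12]$. Since $\chi\le1$, the lemma follows. ∎

Fix $b\ge b_0$. Constants may now depend on $b$ again. Let $d_f(y)$ be the distance from $y$ to $\mathbb R\setminus f([0,1])$.

**Lemma 7.** *For $f\in\mathcal F_{A_0}$, $y\in f([0,1])$ and $0<\delta\le1/4$,*
$$\rho_f([y-\delta,y+\delta])\ge c\,\delta\max(d_f(y),\delta)^{s/\alpha}.$$

*Proof.* We first show that $L_f\ge c\,d_f^{s/\alpha}$ almost everywhere. Write $f=W+g$ and suppose $d_f(y)>0$. Let $k\ge0$ be minimal with $\lambda^k/(1-\lambda)<d_f(y)$. Then $\lambda^k\ge c\,d_f(y)$.

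Since $|W-W_k|\le\lambda^k/(1-\lambda)$, the function $W_k+g$ takes values on both sides of $y$. So it equals $y$ somewhere in a level-$k$ interval $I$. We have $f_I=W+\tilde g$, where $\tilde g=(W_k+g)_I$ is $A_0$-Lipschitz and takes the value $\lambda^{-k}y$. Thus $|\lambda^{-k}y-\tilde g(0)|\le1/2$.

There are only countably many intervals $I$. So, for $y$ outside a null set, Lemma 6 gives
$$L_f(y)\ge\gamma^kL_{f_I}(\lambda^{-k}y)\ge c\gamma^k=c\lambda^{ks/\alpha}\ge c'\,d_f(y)^{s/\alpha}.$$

Now take any $y\in f([0,1])$. By Lemma 6, the interval $f([0,1])$ has length at least $1$. Consider the points at distance between $\delta/2$ and $\delta$ from $y$, in the direction of its midpoint. At all of them, $d_f\ge\frac12\max(d_f(y),\delta)$. Integrating over these points proves the lemma. ∎

*Proof of Theorem A(2).* Assume $\sum\psi_n^{1/s}<\infty$, and fix $M>1$. Say that a ball of radius $r$ has *rank $n$* if $2b^{-n}\le r<2b^{1-n}$. In that case $\Psi(r)\le Cb^{-nD}\psi_n$.

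Consider a packing of $G$ by balls of rank at least $n_0$, where $n_0$ is large. Call a ball of rank $n$ *light* if its $\mu$-measure is less than $Mb^{-nD}\psi_n$. By disjointness, the balls that are not light have total weight at most $C/M$.

Let a light ball of rank $n$ have centre $(x,W(x))$, with $x$ in the level-$n$ interval $I$. Put $f=W_I$ and $y=\lambda^{-n}W(x)$. The ball contains every point of $G$ over $I$ whose height is within $b^{-n}$ of $W(x)$. By Lemma 7, its measure is at least
$$b^{-n}\rho_f([y-\gamma^n,y+\gamma^n])\ge cb^{-nD}\max(d_f(y),\gamma^n)^{s/\alpha}.$$
Hence both $d_f(y)$ and $\gamma^n$ are at most $t_n:=C(M\psi_n)^{\alpha/s}$.

Disjoint balls of rank $n$ centred over the same $I$ have $\gamma^n$-separated values of $y$. So at most $Ct_n\gamma^{-n}$ of them are light. Summing over $I$, the light balls of rank $n$ have total weight at most
$$Cb^n\cdot t_n\gamma^{-n}\cdot b^{-nD}\psi_n\le CM^{\alpha/s}\psi_n^{1/s}.$$
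The whole packing therefore has weight at most
$$\frac CM+CM^{\alpha/s}\sum_{n\ge n_0}\psi_n^{1/s}.$$
Let $n_0\to\infty$ and then $M\to\infty$. This gives $\mathcal P^\Psi(G)\le P^\Psi(G)=0$. ∎
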